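\documentclass[12pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\T{\mathcal T}
\def\SL{\mathrm{SL}}
\def\PSL{\mathrm{PSL}}
\def\rd{\mathrm{red}}
\def\ve{\varepsilon}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ker}{Ker}

\begin{document}

\title[Murphy's law for hyperbolic $3$-manifolds]{Murphy's law for the character and Ptolemy varieties of hyperbolic $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
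We show that the variety of irreducible $\SL(n,\C)$-characters of any finitely generated group is a union of connected components of the corresponding variety of a closed oriented hyperbolic $3$-manifold, and we prove a version for hyperbolic knots in $S^3$. As a result, every affine variety over $\Q$ occurs for $n=3$, and every singularity of such a variety occurs for $n=2$, already in the Ptolemy variety of a knot. Every number field is the Ptolemy field of an isolated point. It is undecidable whether a representation of a hyperbolic $3$-manifold group in $\SL(3,\Z/m\Z)$ lifts to $\SL(3,\Z)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Ptolemy varieties and character varieties}
The Ptolemy varieties of Garoufalidis--Thurston--Zickert \cite{GTZ} give equations for the boundary-unipotent representations of a triangulated $3$-manifold. Garoufalidis--Goerner--Zickert \cite{GGZ} attach a field to each of their points, and prove for $n=2$ that it is the trace field of the representation. These varieties and fields have been computed for large censuses of manifolds. In this paper we ask which of them can occur.

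The question is best posed without a triangulation. For a finitely generated group $\Gamma$, let $X_n(\Gamma)$ be the variety of conjugacy classes of irreducible representations of $\Gamma$ in $\SL(n,\C)$. We write $X_n(M)$ when $\Gamma$ is the group of a manifold $M$, and $X_n(K)$ when it is the group of a knot $K\subset S^3$. Fixing the characteristic polynomial of the meridian to be $p$ gives a subvariety $X_n(K)_p$. For $p=(t-1)^n$ we denote it by $X_n^u(K)$. The reduced $\PSL(2,\C)$-Ptolemy varieties of $K$ are open subsets of $X_2^u(K)$.

The group of an oriented $3$-manifold has a balanced presentation and is constrained by Poincar\'e duality. One might expect this to restrict the components of $X_n(M)$. We show that it does not, even when $M$ is hyperbolic.

\subsection{Earlier work}
A class of spaces in which all singularities appear is said to satisfy \emph{Murphy's law} \cite{Vakil}. The result closest to ours is due to Kapovich--Millson \cite{KM}: up to a smooth factor, every germ of a scheme over $\Q$ at a rational point is a germ of the $\SL(2,\C)$-representation scheme of a closed $3$-manifold. Their manifolds contain two-sided projective planes, so they are neither orientable nor hyperbolic, and the projective planes are essential to their argument. For abstract groups, Rapinchuk \cite{Rapinchuk} realized every affine variety over $\Q$ in a character variety, using groups of elementary matrices.

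Knots whose character varieties have many components, or components of large dimension, were found by Ohtsuki--Riley--Sakuma \cite{ORS}, Cooper--Long \cite{CL} and Paoluzzi--Porti \cite{PP}. Any epimorphism $\pi_1(M)\to G$ embeds $X_n(G)$ as a closed subset of $X_n(M)$, and such epimorphisms are easy to find. The difficulty is to make the image \emph{open}, that is, to prevent the representations of $G$ from acquiring new deformations.

\subsection{Our results}
Varieties are assumed to have no nilpotents, and they need not be irreducible. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group and let $N\geq1$.
\begin{enumerate}
\item[(a)] There are a closed oriented hyperbolic $3$-manifold $M$ and an epimorphism $\pi_1(M)\to G$ which, for each $n\leq N$, identifies $X_n(G)$ with a union of connected components of $X_n(M)$. If $G$ is perfect, $M$ can be chosen to be an integral homology sphere.
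\item[(b)] Suppose that $G$ is normally generated by an element $g$. There are a hyperbolic knot $K\subset S^3$ and an epimorphism $\pi_1(S^3\setminus K)\to G$, taking a meridian to $g$, which for each $n\leq N$ and each $p$ identifies $X_n(G)\cap X_n(K)_p$ with a union of connected components of $X_n(K)_p$.
\end{enumerate}
\end{theorem}

The identifications are isomorphisms of varieties. They are defined over $\Q$ in (a), and in (b) when $p$ has rational coefficients. Suitable choices of $G$ give Murphy's law.

\begin{theorem}\label{thm:murphy}
Let $V$ be a non-empty affine variety over $\Q$.
\begin{enumerate}
\item[(a)] There are a hyperbolic integral homology sphere $M$ and a hyperbolic knot $K$ such that $V$ is isomorphic over $\Q$ to a union of connected components of $X_3(M)$, and also of $X_3^u(K)$.
\item[(b)] Every point of $V$ has a Zariski open neighborhood $U$, defined over $\Q$, for which the same holds with $X_2(M)$ and $X_2^u(K)$.
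\item[(c)] For $U$ as in (b), there are a hyperbolic knot $K$ and a finite set $F\subset\C$ such that $U\times(\C\setminus F)$ is isomorphic to an open subset of $X_2(K)$.
\end{enumerate}
\end{theorem}

By (a), the components of $X_3(M)$ have all homotopy types of finite connected complexes. Indeed, a simplicial complex is homotopy equivalent to the union of the complex affine spans of its simplices in $\{\sum x_i=1\}$. In the notation of \cite{GGZ}, part (b) reads as follows.

\begin{corollary}\label{cor:ptolemy}
Every point of an affine variety over $\Q$ has an open neighborhood that is isomorphic over $\Q$ to an open subset of a reduced Ptolemy variety $P_2^\sigma(\T)_\rd$, where $\T$ is an ideal triangulation of a hyperbolic knot complement. In particular, every number field is the Ptolemy field of an isolated point of such a variety.
\end{corollary}

The \emph{universal character ring} of a knot is the ring of invariant functions on its $\SL(2,\C)$-representation scheme. L\^e--Tran \cite{LT} conjectured that it has no nilpotents. We do not claim the first counterexample, but we find that the failure is unbounded.

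\begin{corollary}\label{cor:nilpotent}
For every $s$ there is a hyperbolic knot whose universal character ring has multiplicity at least $s$ along an irreducible component.
\end{corollary}

Representations over $\C$ and over finite rings can be computed from a triangulation. Representations over $\Z$ behave differently.

\begin{theorem}\label{thm:undecidable}
There is no algorithm which, given a hyperbolic integral homology sphere $M$, an integer $m$ and a homomorphism $\pi_1(M)\to\SL(3,\Z/m\Z)$, decides whether the homomorphism lifts to $\SL(3,\Z)$.
\end{theorem}

\begin{remark}\label{rm:scheme}
Unlike the theorem of \cite{KM}, Theorem~\ref{thm:main} does not hold for schemes. A Heegaard splitting presents the character scheme of a closed oriented $3$-manifold, near an irreducible character, as the intersection of two smooth half-dimensional subschemes of a smooth scheme. The local ring of an isolated point is therefore a complete intersection, and $\C[x,y]/(x,y)^2$ never occurs.
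\end{remark}

\begin{remark}
We do not control the remaining components of $X_n(M)$. In particular, we say nothing about the geometric representation, whose trace field is the subject of Neumann's realization conjecture \cite{Neumann}.
\end{remark}

The proof of Theorem~\ref{thm:main} has two steps. In Section~\ref{sec:eigen} we show that after almost any $1/k$ surgery on a link, the eigenvalues of the longitudes cannot vary. If the link lies in the kernel of the map to $G$, its longitudes thus stay unipotent when a representation of $G$ is deformed. In Section~\ref{sec:link} we construct a link for which unipotent longitudes must be trivial.

\section{Notation}\label{sec:notation}

\subsection{Representations}
Let $R_n(\Gamma)$ be the affine variety of homomorphisms $\Gamma\to\SL(n,\C)$. The variety $X_n(\Gamma)$ is open in the affine quotient of $R_n(\Gamma)$, whose coordinate ring is generated by traces \cite{Procesi}. An epimorphism $\phi\colon\Gamma\to G$ thus induces closed embeddings $R_n(G)\subset R_n(\Gamma)$ and $X_n(G)\subset X_n(\Gamma)$, both defined over $\Q$.

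\begin{lemma}\label{lem:curves}
Let $S\subset R_n(\Gamma)$ be closed and invariant under conjugation, and let $\overline S\subset X_n(\Gamma)$ be the image of its irreducible representations. Suppose that every irreducible curve in $S$ that contains an irreducible representation of $G$ lies in $R_n(G)$. Then $X_n(G)\cap\overline S$ is a union of connected components of $\overline S$.
\end{lemma}
\begin{proof}
Any two points of an irreducible variety lie on an irreducible curve. Hence every irreducible component of $S$ that contains an irreducible representation of $G$ lies in $R_n(G)$. The irreducible representations of $G$ in $S$ therefore form an open invariant subset of $S$, and its image in $\overline S$ is open. The image is also closed.
\end{proof}

\subsection{Orders}\label{sub:orders}
Let $C\subset R_n(\Gamma)$ be an irreducible curve through a point $\rho_0\in R_n(G)$. A branch of $C$ at $\rho_0$ gives a representation $\rho\colon\Gamma\to\SL(n,\C[[\ve]])$ that reduces to $\rho_0$. The curve lies in $R_n(G)$ if and only if $\rho$ factors through $G$.

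For $\gamma\in\Gamma$, let $\ord(\gamma)\in\{0,1,\dots,\infty\}$ be the order of vanishing of $\rho(\gamma)-I$. If it is finite, we call the first non-zero coefficient of $\rho(\gamma)-I$ the \emph{leading term} of $\gamma$. We shall use the following facts.
\begin{itemize}
\item The elements of order at least $d$ form a normal subgroup. For $d=1$ it contains $\Ker(\phi)$.
\item If $\rho(\gamma)\equiv I+\ve^dX$ modulo $\ve^{d+1}$ and $\rho(\gamma')\equiv I+\ve^{d'}X'$ modulo $\ve^{d'+1}$, with $d,d'\geq1$, then
\begin{equation}\label{eq:commutator}
\rho([\gamma,\gamma'])\equiv I+\ve^{d+d'}[X,X']\pmod{\ve^{d+d'+1}}.
\end{equation}
\item If $\rho(\gamma)\neq I$ is unipotent, the leading term of $\gamma$ is nilpotent.
\end{itemize}

\section{Eigenvalues and Dehn filling}\label{sec:eigen}

Let $E$ be a compact connected oriented $3$-manifold whose boundary consists of tori $T_1,\dots,T_\ell$, and possibly one more torus $T_0$. Choose a basis $\mu_i,\lambda_i$ of $\pi_1(T_i)$ with intersection number $+1$ in $\partial E$. Let $E_k$ be obtained by filling $T_i$ along $\mu_i\lambda_i^k$ for every $i\geq1$. An irreducible curve in $R_n(\pi_1(E_k))$ is \emph{admissible} if the characteristic polynomial of $\mu_0$ is constant on it. If there is no $T_0$, all irreducible curves are admissible.

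\begin{proposition}\label{prop:constant}
Fix $n$. For all but finitely many $k\in\Z$, the characteristic polynomials of $\lambda_1,\dots,\lambda_\ell$ are constant on every admissible curve.
\end{proposition}

The proof is modeled on Hatcher's finiteness theorem for boundary slopes \cite{Hatcher}. It uses the symplectic form on peripheral eigenvalues, which is familiar from \cite{NZ,CCGLS} and, in higher rank, from \cite{GZ}.

\subsection{The symplectic form}
Let $Z$ be the variety of representations $\rho\in R_n(\pi_1(E))$ together with, for each boundary torus $T_i$, a complete flag invariant under $\rho(\pi_1(T_i))$. The projection $Z\to R_n(\pi_1(E))$ is proper and surjective. Let $\alpha_{ij}$ and $\beta_{ij}$ be the eigenvalues of $\rho(\mu_i)$ and $\rho(\lambda_i)$ on the $j$th graded piece of the $i$th flag. They are regular functions on $Z$ without zeros.

\begin{lemma}\label{lem:isotropic}
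The form $\omega=\sum_{i,j}d\log\alpha_{ij}\wedge d\log\beta_{ij}$ pulls back to zero on every smooth variety that maps to $Z$.
\end{lemma}
\begin{proof}
Two tangent vectors at a point give cocycles $u,u'\colon\pi_1(E)\to\mathfrak{sl}(n,\C)$, of the form $\gamma\mapsto\dot\rho(\gamma)\rho(\gamma)^{-1}$. Their cup product with respect to the trace form is a class in $H^2(E;\C)$, so it vanishes on $[\partial E]$.

To evaluate it on $T_i$, conjugate by a local holomorphic family of matrices that makes the $i$th flag standard. This changes the cocycles by coboundaries, and it makes $\rho$, $u$ and $u'$ upper triangular on $\pi_1(T_i)$. The value on $T_i$ is
\[
\Tr\big(u(\mu_i)\Ad_{\rho(\mu_i)}u'(\lambda_i)\big)-\Tr\big(u(\lambda_i)\Ad_{\rho(\lambda_i)}u'(\mu_i)\big).
\]
Only diagonal entries contribute, and these are the logarithmic derivatives of the $\alpha_{ij}$ and $\beta_{ij}$. Summing over $i$ gives $\omega=0$.
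\end{proof}

\subsection{Proof of Proposition~\ref{prop:constant}}
For each irreducible component of $Z$, choose a resolution of singularities $Z'$, and a smooth projective compactification of $Z'$ whose boundary has simple normal crossings. A boundary divisor $D$ has an \emph{order vector} $(\mathbf a_D,\mathbf b_D)$, which lists the orders along $D$ of the $\alpha_{ij}$ and of the $\beta_{ij}$. Near a boundary point, each of these functions is a unit times a monomial in local equations of the boundary divisors. If $D$ and $D'$ meet, the double residue of $\omega$ along $D\cap D'$ is
\begin{equation}\label{eq:pairing}
\mathbf a_D\cdot\mathbf b_{D'}-\mathbf a_{D'}\cdot\mathbf b_D,
\end{equation}
where the dot is the Euclidean inner product. By Lemma~\ref{lem:isotropic} this is zero. The order vectors of the divisors through a given point therefore span a real subspace $\Lambda$ that is isotropic for \eqref{eq:pairing}. Only finitely many subspaces $\Lambda$ arise, and they do not depend on $k$.

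Suppose that the conclusion fails for $k$, on an admissible curve $C$. Choose an irreducible curve $C'$ in some $Z'$ that dominates $C$. Some $\beta_{ij}$ with $i\geq1$ is non-constant on $C'$, so it has non-zero order at a point of the smooth completion of $C'$. The vector $(\mathbf a,\mathbf b)$ of orders at that point is a linear combination of the order vectors of the divisors through its image, so it lies in some $\Lambda$. Since the $\alpha_{0j}$ are constant on $C'$, and $\alpha_{ij}\beta_{ij}^k=1$ for $i\geq1$, we have
\[
a_{0j}=0,\qquad a_{ij}=-k\,b_{ij}\quad(i\geq1),\qquad \mathbf b^+:=(b_{ij})_{i\geq1}\neq0.
\]
If $k'\neq k$ gives a vector $(\mathbf a',\mathbf b')$ in the same $\Lambda$, then
\[
0=\mathbf a\cdot\mathbf b'-\mathbf a'\cdot\mathbf b=(k'-k)\,\mathbf b^+\cdot\mathbf b'^+ .
\]
Distinct values of $k$ thus give orthogonal non-zero vectors in $\R^{\ell n}$. Hence each $\Lambda$ accounts for at most $\ell n$ values of $k$. \qed

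\section{The surgery link}\label{sec:link}

\subsection{The setup of the proof}
Let $Y$ be a closed connected oriented $3$-manifold, let $K\subset Y$ be a knot or the empty set, and let $\phi\colon\pi_1(Y\setminus K)\to G$ be an epimorphism. Fix $N$.

Given a framed link $\mathcal L\subset Y\setminus K$ whose components lie in $\Ker(\phi)$, let $E$ be the exterior of $K\cup\mathcal L$. We use the notation of Section~\ref{sec:eigen}, with $T_0$ the torus around $K$ and $\mu_0$ its meridian. Thus $E_k$ is the exterior of $K$ in the manifold $Y_k$ obtained by $1/k$ surgery on each component of $\mathcal L$. The map $\pi_1(E)\to G$ kills the meridians and longitudes of $\mathcal L$, so it induces an epimorphism $\pi_1(E_k)\to G$. We denote all of these maps by $\phi$.

\begin{proposition}\label{prop:link}
The link $\mathcal L$ can be chosen so that the following holds for all but finitely many $k$. For $n\leq N$, every admissible curve in $R_n(\pi_1(E_k))$ that contains an irreducible representation of $G$ lies in $R_n(G)$. Moreover, if $Y$ is an integral homology sphere, so is $Y_k$, and if $Y=S^3$, then $Y_k=S^3$.
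\end{proposition}

Since representation varieties are Noetherian, there are $w_1,\dots,w_r\in\Ker(\phi)$ such that a representation of $\pi_1(Y\setminus K)$ in $\SL(n,\C)$, $n\leq N$, factors through $G$ as soon as it kills them. Fix a finite symmetric generating set of $G$, and let $B\subset G$ be the set of elements of length at most $N^2$.

\subsection{Bracket monomials}
A \emph{bracket monomial} of length $1$ is a letter $x_g$ with $g\in B$. If $c$ and $c'$ are bracket monomials, so is $[c,c']$, and the lengths add. A monomial can be evaluated on group elements, using commutators, or on matrices, using Lie brackets.

\begin{lemma}\label{lem:brackets}
There is an integer $L$ with the following property. Let $\rho_0\colon G\to\SL(n,\C)$ be irreducible with $n\leq N$, let $X$ be an $n\times n$ matrix, and put $X_g=\rho_0(g)X\rho_0(g)^{-1}$. If every bracket monomial of length at most $L$ in the $X_g$, $g\in B$, is nilpotent, then $X=0$.
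\end{lemma}
\begin{proof}
Consider the $B$-tuples of $n\times n$ matrices on which all monomials of length at most $L$ are nilpotent. As $L$ grows, they form a descending chain of algebraic sets. Choose $L$ so that the chain has stabilized for every $n\leq N$.

The values of all monomials in the $X_g$ then form a set of nilpotent matrices that is closed under the Lie bracket. By Jacobson's form of Engel's theorem \cite[Ch.~II, \S2]{Jacobson}, such a set has a non-zero common kernel. The span of the $X_g$ with $g$ of length at most $j$ grows with $j$ until it becomes invariant under $G$, and this takes at most $n^2$ steps. The common kernel of the $X_g$, $g\in B$, is therefore invariant under $\rho_0(G)$. By irreducibility it is all of $\C^n$.
\end{proof}

\subsection{Definition of the link}
The link has components of two kinds. The first are disjoint framed knots $W_1,\dots,W_r$ in $Y\setminus K$, freely homotopic to $w_1,\dots,w_r$. Let $W$ be their union, and let $\lambda_i$ be the longitude of $W_i$.

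There is one component of the second kind for each pair $(i,c)$, where $1\leq i\leq r$ and $c$ is a bracket monomial of length between $2$ and $L$. Take one parallel copy of $\lambda_i$ for each $g\in B$, and join these copies by arcs to a point near the base point. We use different copies for different pairs, and make all the resulting graphs disjoint from each other and from $K\cup W$. A thin neighborhood of the graph is a handlebody $H_{i,c}$, and its loops form a basis $(x_g)_{g\in B}$ of $\pi_1(H_{i,c})$. The homotopy classes of the arcs in $Y\setminus K$ are at our disposal. We choose them so that
\begin{equation}\label{eq:loops}
x_g=\gamma_g\lambda_i\gamma_g^{-1}\quad\text{in }\pi_1\big(Y\setminus(K\cup W)\big),\qquad\text{with }\phi(\gamma_g)=g.
\end{equation}
Let $J=J_{i,c}$ be a knot in $H=H_{i,c}$ that represents the commutator $c(x)$. It is null-homologous in $H$, and we frame it by the longitude $\lambda_J$ that is null-homologous in $H\setminus J$. Let $\mathcal L$ be the union of $W$ and all the knots $J_{i,c}$.

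Lift the $x_g$ to $\pi_1(H\setminus J)$. The kernel of $\pi_1(H\setminus J)\to\pi_1(H)$ is normally generated by the meridian $\mu_J$, which has infinite order in $H_1(H\setminus J)$. For a suitable path from $J$ to the base point we thus have
\begin{equation}\label{eq:longitude}
\lambda_J=c(x)\prod_\nu h_\nu\mu_J^{e_\nu}h_\nu^{-1},\qquad h_\nu\in\pi_1(H\setminus J),\qquad\sum_\nu e_\nu=0.
\end{equation}
By \eqref{eq:loops}, $\phi$ is trivial on $\pi_1(H)$. In particular, $\phi(h_\nu)=1$.

\subsection{The ambient manifold}
We now arrange the last sentence of Proposition~\ref{prop:link}.

\subsubsection{Case 1: $Y$ is a homology sphere}
By changing crossings between the $W_i$, we make their linking numbers zero, and we give them their preferred longitudes. Each $J_{i,c}$ is null-homologous in a handlebody that misses the other components. All linking numbers and framings of $\mathcal L$ are then zero, so $Y_k$ is a homology sphere.

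\subsubsection{Case 2: $Y=S^3$}
In a diagram of $K\cup W$, change crossings of $W$ with itself until $W$ is a trivial link. This preserves the homotopy classes of the $W_i$ in $S^3\setminus K$. Give the $W_i$ their preferred longitudes. The $W_i$ and all their parallel copies bound disjoint disks, which we take to be transverse to $K$.

The joining arcs can be chosen to miss the interiors of these disks. Indeed, an intersection point can be slid off a disk along a path to its boundary that avoids $K$, and this is a homotopy in $S^3\setminus K$. Each graph, together with the disks bounded by its loops, then has a ball neighborhood. These balls are disjoint from each other and from the disks of $W$.

In its ball, $H_{i,c}$ is a thickened planar surface. Changing crossings in a diagram on this surface, we make $J_{i,c}$ unknotted. Then $\mathcal L$ is a trivial link with its preferred framing, so $Y_k=S^3$.

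\subsection{Proof of Proposition~\ref{prop:link}}
Let $k$ satisfy the conclusion of Proposition~\ref{prop:constant} for every $n\leq N$. Let $C$ be an admissible curve through an irreducible representation $\rho_0$ of $G$, and let $\rho$ be a branch of $C$ at $\rho_0$, as in Section~\ref{sub:orders}. The longitudes of $\mathcal L$ are trivial under $\rho_0$, so they are unipotent under $\rho$. On each component of $\mathcal L$ we have $\rho(\mu)=\rho(\lambda)^{-k}$, so $\ord(\mu)\geq\ord(\lambda)\geq1$.

\begin{lemma}\label{lem:leading}
For $J=J_{i,c}$, the elements $\lambda_J$ and $c(x)$ have the same order. If this order is finite, they have the same leading term.
\end{lemma}
\begin{proof}
If $\ord(\lambda_J)=\infty$, then $\rho(\mu_J)=I$, and \eqref{eq:longitude} gives $\rho(c(x))=I$. Suppose that $\ord(\lambda_J)=j<\infty$. Since $\ord(h_\nu)\geq1$ and $\ord(\mu_J)\geq j$, formula \eqref{eq:commutator} shows that $\rho(h_\nu)$ and $\rho(\mu_J)$ commute modulo $\ve^{j+1}$. As $\sum e_\nu=0$, the product in \eqref{eq:longitude} has order greater than $j$. The result follows.
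\end{proof}

Let $d$ be the least order of a longitude of $\mathcal L$, and suppose that $d<\infty$. By \eqref{eq:loops}, in $\pi_1(E)$ each $x_g$ differs from $\gamma_g\lambda_i\gamma_g^{-1}$ by a product of conjugates of meridians of components of the second kind. Hence all the $x_g$ have order at least $d$. By \eqref{eq:commutator} and Lemma~\ref{lem:leading}, the longitudes and meridians of the second kind have order at least $2d$.

It follows that $d=\ord(\lambda_i)$ for some $i$. Let $X\neq0$ be the leading term of $\lambda_i$. It is nilpotent, and so are its conjugates $X_g=\rho_0(g)X\rho_0(g)^{-1}$. Let $c$ be a monomial of length $s$, with $2\leq s\leq L$. Since $2d>d$, the loops of $H_{i,c}$ satisfy
\[
\rho(x_g)\equiv I+\ve^dX_g\pmod{\ve^{d+1}}.
\]
By \eqref{eq:commutator} we obtain
\[
\rho(c(x))\equiv I+\ve^{sd}\,c\big((X_g)_{g\in B}\big)\pmod{\ve^{sd+1}}.
\]
By Lemma~\ref{lem:leading}, the matrix $c((X_g)_{g\in B})$ is either zero or the leading term of the longitude of $J_{i,c}$. That longitude is unipotent, so the matrix is nilpotent in both cases. Lemma~\ref{lem:brackets} now gives $X=0$, a contradiction.

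Thus $d=\infty$. All representations in $C$ kill the meridians of $\mathcal L$, so they factor through $\pi_1(Y\setminus K)$. They also kill $w_1,\dots,w_r$, so they factor through $G$. \qed

\section{Hyperbolic manifolds}\label{sec:hyperbolic}

\subsection{Imitations}
We obtain hyperbolicity from Kawauchi's imitation theory. The following combines the existence of hyperbolic almost identical imitations \cite{Kawauchi2} with the basic properties of imitation maps \cite{Kawauchi1}.

\begin{theorem}[Kawauchi]\label{thm:kawauchi}
Let $K$ be a knot in a closed connected oriented $3$-manifold $Y$. There are a knot $K^*\subset Y$ with hyperbolic complement and a map from the exterior of $K^*$ to the exterior of $K$ with the following properties. On the boundary it is a homeomorphism that preserves the meridian. On fundamental groups it is an epimorphism with perfect kernel.
\end{theorem}

\begin{lemma}\label{lem:perfect}
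If $\Gamma^*\to\Gamma$ is an epimorphism of finitely generated groups with perfect kernel, then $X_n(\Gamma)$ is open and closed in $X_n(\Gamma^*)$ for every $n$.
\end{lemma}
\begin{proof}
Take a branch of an irreducible curve in $R_n(\Gamma^*)$ at a point of $R_n(\Gamma)$, and let $d\geq1$ be the least order of an element of the kernel. The kernel is generated by commutators of its own elements, so $d\geq2d$ by \eqref{eq:commutator}. Hence $d=\infty$, and Lemma~\ref{lem:curves} applies.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

\subsubsection{Knots}
By a theorem of Gonz\'alez-Acu\~na \cite{GA} (see also Johnson \cite{Johnson}), a finitely generated group that is normally generated by $g$ is a quotient of a knot group, by a map taking a meridian to $g$. Apply Proposition~\ref{prop:link} to such a knot. In Lemma~\ref{lem:curves}, take $S$ to be the set of representations in which the meridian has characteristic polynomial $p$. This gives a knot in $S^3$ that has all the properties in (b), except perhaps hyperbolicity. By Theorem~\ref{thm:kawauchi} and Lemma~\ref{lem:perfect}, we can replace it by a hyperbolic knot.

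\subsubsection{Closed manifolds}
Let $g_1,\dots,g_q$ generate $G$. The group of $Y=\#^q(S^1\times S^2)$ is free on generators $y_1,\dots,y_q$, so it maps onto $G$.

If $G$ is perfect, we use a different $Y$. Write $g_j=v_j(g_1,\dots,g_q)$, where $v_j$ is a product of commutators. Attach $2$-handles to $\natural^q(S^1\times D^3)$ along curves representing the words $y_j^{-1}v_j(y_1,\dots,y_q)$. The result is an acyclic $4$-manifold whose group maps onto $G$. Its boundary $Y$ is a homology sphere, and $\pi_1(Y)$ maps onto the group of the $4$-manifold.

Proposition~\ref{prop:link}, with $K$ empty, and Lemma~\ref{lem:curves} give a manifold $Y'$ that has all the properties in (a), except perhaps hyperbolicity. Apply Theorem~\ref{thm:kawauchi} to an unknot in a ball of $Y'$. Fill the exterior of the unknot along the slope $1/j$, which gives back $Y'$, and fill the hyperbolic exterior along the corresponding slope. For large $j$, the second filling $M$ is hyperbolic by Thurston's Dehn filling theorem \cite{Thurston}.

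The kernel of the induced epimorphism $\pi_1(M)\to\pi_1(Y')$ is a quotient of the perfect kernel in Theorem~\ref{thm:kawauchi}, so it is perfect. Hence $H_1(M)=H_1(Y')$, and Lemma~\ref{lem:perfect} concludes the proof. \qed

\section{Groups with a prescribed character variety}\label{sec:groups}

We use groups of elementary matrices over a ring $A$, whose representations come from ring homomorphisms $A\to\C$. The idea goes back to Borel--Tits \cite{BT}, and it was applied to character varieties by Rapinchuk \cite{Rapinchuk}. We prove the two cases that we need.

\subsection{The case $n=3$}
Let $A$ be a finitely generated commutative ring containing $\Z$, and let $E_3(A)$ be the group generated by the elementary matrices $e_{ij}(a)$. For distinct $i,j,l$ we have
\begin{equation}\label{eq:steinberg}
[e_{ij}(a),e_{jl}(b)]=e_{il}(ab).
\end{equation}
Hence $E_3(A)$ is finitely generated and perfect. It is normally generated by the unipotent matrix $g=e_{12}(1)e_{23}(1)$, because $[g,e_{12}(a)]=e_{13}(-a)$.

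\begin{lemma}\label{lem:E3}
The representations induced by ring homomorphisms $A\to\C$ form an open and closed subset of $X_3(E_3(A))$. It is isomorphic over $\Q$ to the variety of $A\otimes\Q$.
\end{lemma}
\begin{proof}
The standard representation of $\SL(3,\Z)$ is locally rigid \cite{Margulis}. The characters of $E_3(A)$ that restrict to its character therefore form an open and closed set. Let $\rho$ have such a character. After conjugation, $\rho$ is the identity on $\SL(3,\Z)$.

The matrix $\rho(e_{ij}(a))$ commutes with $e_{il}(1)$ and $e_{lj}(1)$, so it is a scalar multiple of a matrix $e_{ij}(f_{ij}(a))$. By \eqref{eq:steinberg}, the scalars are $1$ and $f_{il}(ab)=f_{ij}(a)f_{jl}(b)$. Since $f_{ij}(1)=1$, the $f_{ij}$ all agree. They are additive, so they define a ring homomorphism.

Conversely, every ring homomorphism gives such a representation. The identity
\begin{equation}\label{eq:trace3}
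\Tr\big(e_{12}(a)e_{21}(1)\big)=3+a
\end{equation}
shows that traces generate $A\otimes\Q$. The map from the variety of $A\otimes\Q$ is thus a closed embedding.
\end{proof}

\subsection{The case $n=2$}
Call a commutative ring $A\supset\Z[1/6]$ \emph{good} if it is generated over $\Z[1/6]$ by finitely many elements $y_j^{\pm1}$ and $(y_j+1)^{\pm1}$. Let $\mathcal U$ be the group of units generated by $2$, $3$, the $y_j$ and the $y_j+1$. The additive span of the squares in $\mathcal U$ is a subring. It contains $1/2$ and $1/3$, and it contains $y_j$ because $2y_j=(y_j+1)^2-y_j^2-1$. It then contains the inverses of $y_j$ and $y_j+1$ as well, so it equals $A$.

For $a\in A$ and a unit $t$, put
\[
u(a)=\begin{pmatrix}1&a\\0&1\end{pmatrix},\qquad l(a)=\begin{pmatrix}1&0\\a&1\end{pmatrix},\qquad w(t)=u(t)l(-t^{-1})u(t),\qquad h(t)=w(t)w(1)^{-1}.
\]
Then $h(t)=\mathrm{diag}(t,t^{-1})$, and
\begin{equation}\label{eq:E2}
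w(t)u(a)w(t)^{-1}=l(-t^{-2}a),\qquad h(t)u(a)h(t)^{-1}=u(t^2a).
\end{equation}
Let $E_2(A)$ be the group generated by the $u(a)$ and $l(a)$. For a good ring, it is generated by $u(1)$, $w(1)$ and $h(\mathcal U)$, so it is finitely generated. By \eqref{eq:E2}, it is perfect, and it is normally generated by $h(t)$ whenever $t^2-1$ is a unit. It is also normally generated by $u(1)$, since the normal closure of $u(1)$ contains $w(1)$, $w(2)$ and hence $h(2)$.

\begin{lemma}\label{lem:E2}
Let $A$ be good. The subset of $X_2(E_2(A))$ on which $u(1)$ has trace $2$ is open and closed. It is isomorphic over $\Q$ to the variety of $A\otimes\Q$.
\end{lemma}
\begin{proof}
The element $u(1)$ is conjugate to its fourth power, so its trace takes finitely many values. This proves the first claim.

Let $\rho$ be irreducible with $\Tr\rho(u(1))=2$. Since $u(1)$ normally generates, $\rho(u(1))\neq I$, and we may assume that $\rho(u(1))=u(1)$. Write $w=w(1)$. The matrix $\rho(l(-1))$ is the conjugate of $u(1)$ by $\rho(w)$. Suppose that it is upper triangular. Then $\rho(w)$ is unipotent and of finite order, so it is trivial. This gives $\rho(l(-1))=u(1)$ and $\rho(w)=u(3)$, a contradiction.

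After conjugating by some $u(z)$, we may therefore assume that $\rho(l(-1))=l(z')$ for some $z'\in\C$. Now $\rho(w)$ conjugates $u(1)$ to a lower triangular matrix, so its upper left entry $1+z'$ vanishes. Hence $\rho(w)=w$.

The matrix $\rho(u(a))$ is the square of a matrix commuting with $u(1)$. It thus equals $u(f(a))$, where $f\colon A\to\C$ is additive and $f(1)=1$. Conjugating by $w$ gives $\rho(l(a))=l(f(a))$. For a unit $t$, the matrix $\rho(w(t))$ conjugates $u(1)$ to a lower triangular matrix, so its upper left entry $1-f(t)f(t^{-1})$ vanishes. Hence $\rho(w(t))=w(f(t))$ and $\rho(h(t))=h(f(t))$. By \eqref{eq:E2},
\[
f(t^2a)=f(t)^2f(a)=f(t^2)f(a).
\]
Squares of units span $A$, so $f$ is a ring homomorphism.

Conversely, every ring homomorphism gives an irreducible representation. Since $\Tr(u(a)l(1))=2+a$, we obtain a closed embedding as in Lemma~\ref{lem:E3}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:murphy}}
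Let $x_1,\dots,x_q$ be coordinates on $V$.

For (a), let $A$ be the subring of $\Q[V]$ that they generate. Apply both parts of Theorem~\ref{thm:main} to $E_3(A)$, with $g=e_{12}(1)e_{23}(1)$, and use Lemma~\ref{lem:E3}.

For (b), add integers to the coordinates to get functions $y_j$ such that no $y_j$ or $y_j+1$ vanishes at the given point. Let $U\subset V$ be the open set where none of them vanishes. They generate a good ring $A$ with $A\otimes\Q=\Q[U]$. Apply Theorem~\ref{thm:main} to $E_2(A)$, with $g=u(1)$, and use Lemma~\ref{lem:E2}.

For (c), adjoin a variable $z$ and the inverses of $z$, $z-1$ and $z+1$. This gives a good ring $A'$, whose variety is $U'=U\times(\C\setminus\{0,\pm1\})$. Apply Theorem~\ref{thm:main}(b) to $E_2(A')$, with $g=h(z)$. Then $U'$ is closed in $X_2(K)$, and it meets each level set of the meridian trace $\tau$ in a union of connected components. On $U'$ we have $\tau=z+z^{-1}$.

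Let $Z_0$ be an irreducible component of $X_2(K)$ that is not contained in $U'$. We claim that $\tau$ takes finitely many values on $Z_0\cap U'$. This is clear if $\tau$ is constant on $Z_0$. Otherwise, each level set of $\tau$ in $Z_0$ has pure codimension one, and any of its irreducible components that meets $U'$ lies in $U'$. The proper closed subset $Z_0\cap U'$ of $Z_0$ contains only finitely many irreducible subvarieties of codimension one. This proves the claim.

After removing finitely many values of $z$, the set $U'$ therefore misses every such $Z_0$, so it is open in $X_2(K)$. \qed

\section{Applications}\label{sec:applications}

\subsection{Proof of Corollary~\ref{cor:ptolemy}}
Let $\T$ be an ideal triangulation of the exterior of a knot in $S^3$. A boundary-parabolic $\PSL(2,\C)$-representation of the knot group has a unique lift in which the meridian $\mu$ has trace $2$. Close up each edge $e$ of $\T$ to a loop $\delta_e$ by a path in the boundary torus, and put
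\[
t_e=\Tr(\delta_e\mu)-\Tr(\delta_e).
\]
This is a regular function on $X_2^u(K)$. It vanishes exactly when $\delta_e$ preserves the fixed point of $\mu$ in $\C P^1$. The representations that are generic in the sense of \cite{GGZ} thus form the open set where no $t_e$ vanishes.

By \cite[Sec.~1.4]{GGZ}, the disjoint union of the $P_2^\sigma(\T)_\rd$ maps bijectively onto this open set, because the first cohomology of the exterior relative to its boundary vanishes modulo $2$. The map is regular, since traces are Laurent polynomials in the Ptolemy coordinates. Its inverse is regular on each piece, since by \cite[Sec.~5.3]{GGZ} the ratios of the Ptolemy coordinates are, up to signs determined by $\sigma$, the ratios of the $t_e$. The pieces are open and closed, as they are distinguished by the trace $\pm2$ of the longitude. Hence each $P_2^\sigma(\T)_\rd$ is an open subset of $X_2^u(K)$.

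Now take $K$ and $U$ from Theorem~\ref{thm:murphy}(b), and let $\rho$ be the representation at the given point. Since $\rho$ is irreducible and $\rho(\mu)$ is parabolic, the fixed point of $\rho(\mu)$ has an infinite orbit. Under this hypothesis, Kalelkar--Schleimer--Segerman \cite{KSS} construct an ideal triangulation $\T$ in which the two ends of every lifted edge have distinct fixed points. This means that no $t_e$ vanishes at $\rho$, and the first claim follows.

For the second, let $V$ be the spectrum of a number field. Its points give isolated characters, whose trace fields are the embedded copies of that field. By the main theorem of \cite{GGZ}, these are also the Ptolemy fields. \qed

\subsection{Proof of Corollary~\ref{cor:nilpotent}}
Good rings may have nilpotents. Repeat the proof of Theorem~\ref{thm:murphy}(c) with
\[
A'=\Z\big[\tfrac16,\,z,\,\tfrac1{z(z^2-1)}\big][x]\big/(x^s),
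\]
which is good, since $x+1$ and $x+2$ are units. The curve $U'$ is then dense in an irreducible component of the character variety of $K$. Traces generate $A'\otimes\Q$, so the representation of the knot group in $\SL(2,A')$ maps the universal character ring onto $A'\otimes\C$. Its local ring at the generic point of the component thus maps onto $\C(z)[x]/(x^s)$, and has length at least $s$. \qed

\subsection{Proof of Theorem~\ref{thm:undecidable}}
Let $V\subset\C^q$ be the zero set of a non-constant polynomial with integer coefficients. We claim that the following data exist.
\begin{itemize}
\item A hyperbolic integral homology sphere $M$, a presentation of $\pi_1(M)$, and elements $\gamma_1,\dots,\gamma_q\in\pi_1(M)$.
\item Matrices over $\Z[x_1,\dots,x_q]$, one for each generator, which define a representation $\rho_x\in R_3(\pi_1(M))$ for each $x\in V$.
\item A polynomial $e$, with rational coefficients, in the matrix entries of the generators. It takes only the values $0$ and $1$ on $R_3(\pi_1(M))$. Moreover, $e(\rho_x)=1$ for $x\in V$, and $e(\rho)=1$ implies that $(\Tr\rho(\gamma_j)-3)_j\in V$.
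\end{itemize}
Indeed, take $M$ from the proof of Theorem~\ref{thm:murphy}(a), and let $\gamma_j$ map to $e_{12}(x_j)e_{21}(1)$. The copy of $V$ is closed in the affine quotient of $R_3(\pi_1(M))$, by \eqref{eq:trace3}. It is also open there, and defined over $\Q$. We can thus take $e$ to be its indicator function.

Hyperbolic homology spheres can be enumerated \cite{Manning}, and the other conditions can be checked by elimination theory. Such data can therefore be found by a search.

By construction, $V$ has an integer point if and only if there is a representation $\rho\colon\pi_1(M)\to\SL(3,\Z)$ with $e(\rho)=1$. Choose $a\geq1$ such that $ae$ has integer coefficients, and let $m=2a$. An integral representation has $e(\rho)=1$ if and only if $ae(\rho)\equiv a$ modulo $m$, and this depends only on $\rho$ modulo $m$.

List the finitely many homomorphisms $\pi_1(M)\to\SL(3,\Z/m\Z)$ that satisfy this congruence. One of them lifts to $\SL(3,\Z)$ if and only if $V$ has an integer point. An algorithm for the lifting problem would thus solve Hilbert's tenth problem, contrary to Matiyasevich's theorem \cite{Matiyasevich}. \qed

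\end{document}
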